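\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ad}{ad}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\bf Scaling limit of $\mathfrak{so}_3$-invariant integrable spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

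\begin{abstract}
We study the periodic antiferromagnetic $\mathfrak{so}_3$-invariant integrable chain of arbitrary spin $s$. We prove that the time-dependent multi-point correlation functions of the smeared spin density in the ground state converge to those of the currents of the $SU(2)$ Wess--Zumino--Witten model at level $k=2s$. We also prove that the finite-size correction to the ground state energy is given by the central charge $3k/(k+2)$. This establishes the current algebra and the central charge predicted by Affleck. Neither the string hypothesis nor any assumption on zeros of the transfer matrix eigenvalues is used.
\end{abstract}

\section{Introduction}

The quantum inverse scattering method \cite{FST} turns a solution of the Yang--Baxter equation into an integrable spin chain. For the orthogonal $R$-matrix of \cite{ZZ}, Liashyk, Pakuliak, Ragoucy and Slavnov \cite{LPRS} described the Bethe vectors of the $\mathfrak{so}_3$-invariant models and the action of the monodromy matrix on them. Higher ranks and norms were treated in \cite{LP,LPR25,LPR26}. The long-term aim of such constructions is to find the correlation functions of long chains.

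The $\mathfrak{so}_3$ chain with the vector representation at each site is the spin $1$ member of the family of Takhtajan and Babujian \cite{T,B}. The spin $1/2$ member is the Heisenberg antiferromagnet. Affleck \cite{A1,A2} predicted that at low energies the spin $s$ chain is described by the $SU(2)$ Wess--Zumino--Witten (WZW) model \cite{W} at level $k=2s$; see also \cite{AH}. In particular, the spin density should become a sum of two commuting Kac--Moody currents of level $k$, and the central charge should be $3k/(k+2)$.

The central charge has been computed from the string hypothesis, or from assumed zero-free strips of the eigenvalues \cite{B,A2,KBP,S}. The rigorous results closest to ours concern $s=1/2$. They include the condensation of Bethe roots \cite{YY,K,DKKMT} and the convergence of the six-vertex height function to the Gaussian free field, in a range containing the isotropic point \cite{DKLM}. The height function describes one abelian component of the current. Current algebras have also been obtained from free lattice fermions \cite{OS}. We know of no earlier proof that a non-abelian current algebra arises from one of these interacting chains.

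Here we prove both predictions for every $s$ (theorems~\ref{th1} and \ref{th2}). The main observation is the following. On a chain of length $L$, the energies of right and left movers can be read from the transfer matrix at spectral parameters near $\pm\frac2\pi\log L$. The $R$-matrix between these two points differs from the identity by $O(1/\log L)$, so the two monodromy matrices asymptotically commute. This forces the spin density to split into two chiral currents. We then identify their level with the response of the ground state to a twist, which we compute from the fusion relations.

Several tools are borrowed. The fusion relations come from \cite{KRS,KR,KP}, and the dilogarithm calculation follows \cite{KBP,KP}. Chiral transfer matrices are familiar from \cite{BLZ}. Slowly varying rotations were introduced in \cite{LSM}, and the response to a twist was studied in \cite{SS}.

Section~\ref{s2} defines the model. In section~\ref{s3} we identify the ground state and describe the low-lying eigenvalues of the transfer matrix. Section~\ref{s4} states the main results and some consequences. They are proved in section~\ref{s5}.

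\section{Definition of the model}\label{s2}

Fix an integer $k=2s\ge1$. Throughout, $L$ is even. Constants $C$ depend only on $k$ and on the parameters shown as subscripts. Let $V_m$ be the representation of spin $m/2$, with Hermitian generators satisfying $[S^a,S^b]=i\epsilon_{abc}S^c$. Let $P_J$ be the projector onto total spin $J$ in a product of two such spaces. The periodic Hamiltonian on $V_k^{\otimes L}$ is
\begin{equation}\label{ham}
H=\sum_{j=1}^Lh_j,\qquad h=\sum_{J=1}^k\Big(1+\frac12+\dots+\frac1J\Big)P_J,
\end{equation}
where $h_j$ is $h$ acting on the sites $j,j+1$. With $Z_j^a=(S^a_{j+1}-S^a_j)/2$ we also put
\[
H[A]=\sum_je^{iA_jZ^3_j}\,h_j\,e^{-iA_jZ_j^3}.
\]
Conjugation by $\exp(i\sum_jf_jS_j^3)$ adds $f_{j+1}-f_j$ to $A_j$. A rotation by $\pi$ about the first axis reverses the sign of $A$. Hence the spectrum of $H[A]$ depends only on $\pm\sum_jA_j$.

The $R$-matrix on $V_m\otimes V_k$ is \cite{KRS}
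\begin{equation}\label{Rm}
R_m(x)=\sum_JP_J\prod_{l\ne J}\big(x+i\sgn(J-l)(2l+1)\big),
\end{equation}
where $J$ and $l$ run over the spins occurring in $V_m\otimes V_k$. For $m=k=2$ it is the $R$-matrix of \cite{LPRS}, up to a scalar factor and an affine change of $x$. Let $t$ be the anti-automorphism $S^a\mapsto-S^a$, applied to either one of the factors. Crossing symmetry reads
\begin{equation}\label{cross}
R_m(x)^t=(-1)^{\min(m,k)}R_m(-x)=R_m(\bar x)^*.
\end{equation}
For real $x$ we have $R_m(x+i)R_m(x+i)^*=g_m(x)=\prod_r(x^2+r^2)$, where $r$ runs over $|m-k|+2,|m-k|+4,\dots,m+k$. With the same range of $r$ put
\[
\rho_m=\prod_r\gamma_r,\qquad
\gamma_r(x)=4\,\frac{\Gamma(\frac{r+3+ix}4)\Gamma(\frac{r+3-ix}4)}{\Gamma(\frac{r+1+ix}4)\Gamma(\frac{r+1-ix}4)}.
\]
These functions satisfy
\begin{equation}\label{gam}
\gamma_r(x+i)\gamma_r(x-i)=\gamma_{r-1}(x)\gamma_{r+1}(x)=x^2+r^2,\qquad\gamma_1(x)=x\coth\frac{\pi x}4.
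\end{equation}
The function $\rho_m$ has no zeros or poles for $|\Im x|<3$. By \emph{the strip} we always mean $|\Im x|\le1$. There $\gamma_r(x)\sim\sqrt{x^2+r^2}$ as $r+|x|\to\infty$.

For real inhomogeneities with $z_{2j-1}=z_{2j}$, define the monodromy and transfer matrices
\[
T_m(x)=\frac{R_{m,0L}(x-z_L)}{\rho_m(x-z_L)}\cdots\frac{R_{m,01}(x-z_1)}{\rho_m(x-z_1)},\qquad
\cT_m(x;\psi)=\tr_0\big(e^{\psi S_0^3}T_m(x)\big).
\]
Here $0$ labels the auxiliary space $V_m$, and $\cT_0=1$. We omit the twist $\psi$ when it vanishes. Except in the proof of proposition~\ref{ground}, all $z_j$ will be zero.

The monodromy matrices satisfy the $RTT$ relations. In particular, the transfer matrices with a given twist commute. The product of the $m$ matrices $R_1(x+i(m+1-2p))$, $1\le p\le m$, restricted to $V_m$, equals $R_m(x)\prod_{p=1}^{m-k}(x+i(m-k+1-2p))$, the last product being empty for $m\le k$. The quantum determinant of $R_1$ is $x^2+(k+1)^2$. After cancelling these scalars and using \eqref{gam}, the fusion relations \cite{KR,KP,S} become
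\begin{equation}\label{Tsys}
\cT_m(x+i;\psi)\,\cT_m(x-i;\psi)=1+\omega_m(x)\,\cT_{m-1}(x;\psi)\,\cT_{m+1}(x;\psi),\qquad m\ge1.
\end{equation}
Here $\omega_m=1$ for $m\ne k$, and $\omega_k(x)=\prod_j\tanh\frac\pi4(x-z_j)$. Note that $0\le\omega_k\le1$ on $\RR$.

The matrix $T_m(x)$ is unitary for $\Im x=1$, and \eqref{cross} gives $T_m(x)^*=T_m(\bar x)^{t_0}$. Its entries are therefore contractions on both sides of the strip. By the maximum principle,
\begin{equation}\label{contr}
\|T_m(x)_{pq}\|\le1\quad\text{in the strip}.
\end{equation}
Also $\cT_m(x;\psi)^*=\cT_m(\bar x;-\bar\psi)$. The $RTT$ relation for $T_k(x)$ and $T_k(x')$ involves $R_k(x-x'+i)$, which is proportional to $1+O(|x-x'|^{-1})$. Thus, uniformly in $L$,
\begin{equation}\label{comm}
\big\|[T_k(x)_{pq},T_k(x')_{p'q'}]\big\|\le\frac C{|x-x'|},\qquad x,x'\in\RR.
\end{equation}

Finally, $R_k(i)/\rho_k(i)$ is $i^k$ times the permutation. For the homogeneous chain this gives
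\begin{equation}\label{reg}
\cT_k(i)=\pm U,\qquad i\,\cT_k(i;\psi)^{-1}\cT_k'(i;\psi)=H(\psi)-Le_0.
\end{equation}
Here $U$ is the translation, $US_jU^{-1}=S_{j+1}$. The operator $H(\psi)$ is $H[A]$ with $A_L=\pm i\psi$ and all other $A_j$ zero, and
\[
e_0=\sum_{l=1}^k\frac1l-\frac12\Big(\frac{\Gamma'}\Gamma\Big(\frac{k+1}2\Big)-\frac{\Gamma'}\Gamma\Big(\frac12\Big)\Big).
\]

\section{Eigenvalues of the transfer matrices}\label{s3}

\subsection{Zeros and energy}

Let $t_m(x)$, $m\ge0$, be a joint eigenvalue of the $\cT_m(x;\psi)$. Put
\[
Y_m=\omega_mt_{m-1}t_{m+1},\qquad\kappa(x)=\frac1{4\cosh(\pi x/2)},\qquad\text{so that}\quad\int_\RR\kappa=\frac12.
\]
The function $\kappa$ is the Poisson kernel of either side of the strip, seen from $\RR$. By \eqref{Tsys} and subharmonicity,
\begin{equation}\label{sub}
\log|t_m|\le\kappa*\log(1+|Y_m|)\quad\text{on }\RR.
\end{equation}
If $\psi$ is imaginary, then $t_m$ is real on $\RR$ and $1+Y_m(x)=|t_m(x\pm i)|^2$. A nonzero $t_m$ is holomorphic near the strip and behaves like a power at infinity. Its inner--outer factorization therefore has no singular factor:
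\begin{equation}\label{fact}
t_m(x)=\pm\prod_j\tanh\frac{\pi(x-x_j)}4\;\exp\big(\kappa*\log(1+Y_m)\big)(x).
\end{equation}
The $x_j$ are the zeros in the open strip. They form a finite set, invariant under conjugation.

Take $m=k$ and the homogeneous chain. Since $Y_k(y)=O(y^2)$ at $y=0$, we may differentiate \eqref{fact} at $x=i$. By \eqref{reg}, the energy $E$ satisfies
\begin{equation}\label{energy}
E-Le_0=\frac\pi2\sum_j\Re\sech\frac{\pi x_j}2-\int_\RR W\log(1+Y_k),\qquad W(y)=\frac\pi8\,\frac{\cosh(\pi y/2)}{\sinh^2(\pi y/2)}.
\end{equation}
Every term of the sum is positive. For arbitrary $\psi$ we apply the same argument to $t_k(x)\overline{t_k(\bar x)}$. By \eqref{Tsys}, $t_k'/t_k$ takes opposite values at $\pm i$, and we obtain
\begin{equation}\label{enineq}
\Re E-Le_0\ge-\int_\RR W\log(1+|Y_k|).
\end{equation}
In the variable $\xi=e^{-\pi|y|/2}$ we have
\begin{equation}\label{xi}
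W\,|dy|=\frac{1+\xi^2}{2(1-\xi^2)^2}\,|d\xi|,\qquad\omega_k=\Big(\frac{1-\xi}{1+\xi}\Big)^L,\qquad\int_\RR W\omega_k\le\frac CL.
\end{equation}

\subsection{The ground state}

\begin{lemma}\label{comp}
Let $\omega_m\ge0$ be any functions on $\RR$. Suppose that $u_0=v_0=0$ and, for $m\ge1$,
\[
u_m\le\kappa*\log(1+\omega_me^{u_{m-1}+u_{m+1}}),\qquad v_m\ge\kappa*\log(1+\omega_me^{v_{m-1}+v_{m+1}}).
\]
If $d_m=\sup(u_m-v_m)^+$ is finite and $d_m=o(m)$, then $u_m\le v_m$ for all $m$.
\end{lemma}

\begin{proof}
The function $z\mapsto\log(1+\omega e^z)$ is nondecreasing and $1$-Lipschitz. Hence $2d_m\le d_{m-1}+d_{m+1}$. A nonnegative convex sequence with $d_0=0$ and $d_m=o(m)$ vanishes.
\end{proof}

We call $u$ a subsolution and $v$ a supersolution. An eigenvalue with $\psi=0$ is called \emph{zero-free} if none of the $t_m$ vanishes in the strip.

\begin{prop}\label{ground}
The ground state $\Omega_L$ of $H$ is unique and is a singlet. Its eigenvalue $t_m^0$ is zero-free, and on $\RR$
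\begin{equation}\label{tbound}
\max(1,m+1-k)\le t_m^0\le m+1.
\end{equation}
Every joint eigenvalue with imaginary $\psi$ satisfies $|t_m|\le t_m^0$ on $\RR$. If $E_L$ is the ground state energy, then $H[A]\ge E_L$ for all real $A$.
\end{prop}

\begin{proof}
We allow inhomogeneities. A zero-free eigenvalue is positive on $\RR$, since $t_m(\pm\infty)=m+1$. By \eqref{fact}, its logarithm is nonnegative and turns \eqref{sub} into an equality. By \eqref{contr} and lemma~\ref{comp}, it dominates every eigenvalue with imaginary twist. In particular, there is at most one zero-free eigenvalue. Comparison with the subsolution $\log\max(1,m+1-k)$ gives \eqref{tbound}. We now show that such an eigenvalue occurs exactly once on the space of singlets.

\emph{Large $m+|x|$.} As $m\to\infty$, formula \eqref{Rm} gives, uniformly in the strip,
\[
R_{m,0j}(x)/\rho_m(x)=\exp\big(2i\varphi\,S_0\cdot S_j/m\big)+o(1),\qquad\varphi=2\arg(\Re x+im).
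\]
The operators $S_0\cdot S_j/m$ are bounded and commute up to $O(1/m)$. Their sum vanishes on $V_m\otimes(\text{singlets})$. For bounded $m$ and $x\to\infty$, the normalized $R$-matrix tends to $\pm1$. Hence, for fixed $L$ and locally uniformly in $z$,
\begin{equation}\label{large}
T_m(x)-1\to0\quad\text{on }V_m\otimes(\text{singlets}),\qquad m+|x|\to\infty.
\end{equation}

\emph{Continuity.} Let $z^{(n)}\to z$. Along a subsequence, orthonormal joint eigenbases of the singlet space converge to such a basis at $z$. If a limiting eigenvalue is zero-free, then so are the approximating ones for large $n$, by \eqref{large}. Conversely, a limit of zero-free eigenvalues has $Y_m\ge0$ on $\RR$. It therefore has $|t_m|\ge1$ on the boundary of the strip, and no interior zeros by Hurwitz's theorem. Thus the multiplicity of the zero-free eigenvalue does not depend on $z$.

\emph{Two sites.} For $L=2$ and $z=0$, crossing symmetry gives the singlet eigenvalue
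\[
\tau_m(x)=\frac1{(k+1)\rho_m(x)^2}\sum_J(2J+1)\prod_{l\ne J}\big(x^2+(2l+1)^2\big).
\]
The zeros of the sum in the variable $x^2$ lie strictly between the points $-(2l+1)^2$, so they have $x^2<-1$. Together with \eqref{large}, this shows that $|\tau_m|\ge(m+1)/C$ in the strip.

\emph{Distant pairs.} Let $z_{2j}=j\Lambda$ with $\Lambda\to\infty$, and let $v$ be the product of the singlets of the pairs $(2j-1,2j)$. Apply \eqref{large} to every pair except the one whose $z_{2j}$ is nearest to $x$. This gives
\[
\|\cT_m(x)v-\tau_m(x-z_{2j})v\|\le o(1)\,(m+1)
\]
uniformly in $m$ and $x$. The Hermitian operator $\sum_j\cT_1(z_{2j})$ tends to a negative multiple of $\sum_jS_{2j-1}\cdot S_{2j}$. The top eigenvalue of this limit is simple, with eigenvector $v$. So for large $\Lambda$ there is a simple joint eigenvalue whose eigenvector is close to $v$. Pairing the last estimate with that eigenvector shows that the eigenvalue is zero-free. The multiplicity is therefore one for all $z$.

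Now let $z=0$. Domination and \eqref{energy} show that the zero-free state minimizes the energy among all eigenstates with imaginary twist. Suppose an untwisted eigenvalue has the same energy. Then $Y_k=Y_k^0$ and $t_k$ has no zeros. Hence $t_m=t_m^0$ for $m=k,k\pm1$, and for all $m$ by \eqref{Tsys}. Finally,
\[
\rho_1(x)^L\cT_1(x)=2x^L-8x^{L-2}\sum_{j<l}S_j\cdot S_l+\dots,
\]
so $t_1$ determines the total spin. The eigenvector is thus a singlet, and is proportional to $\Omega_L$.
\end{proof}

\subsection{Low-lying states}

We normalize $\|\Omega_L\|=1$. Introduce the rescaled energy and its spectral projectors:
\[
\Delta=\frac L{\pi^2}(H-E_L),\qquad N=1+\Delta,\qquad\Pi_K=\mathbf 1(N\le K),\quad K\ge1.
\]
Write $\cT_k(i)=\eta\,e^{-2\pi iP/L}$, where $\eta$ has eigenvalues $\pm1$ and $-L/4<P\le L/4$. Put
\[
H_\pm=\frac12\Big(\frac L{\pi^2}(H-Le_0)\pm P\Big).
\]

\begin{prop}\label{low}
We have $\|N^{-1}(U^2-1)\|\le C/L$. On the range of $\Pi_K$ the operators $H_\pm$ are bounded uniformly in $L$. On this range, for real $x$ and $w=e^{\pi x/2}$ with $w+w^{-1}\le L/C_K$,
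\begin{equation}\label{expan}
\cT_k(x)=\eta\exp\Big(-\frac{2\pi}L\big(wH_++w^{-1}H_-\big)+O_K\big((w+w^{-1})^3L^{-3}\big)\Big).
\end{equation}
\end{prop}

\begin{proof}
Consider a joint eigenvector, and denote eigenvalues by the same letters as operators. By \eqref{contr}, $|Y_k|\le C|\omega_k|$ in the strip. So \eqref{energy} and \eqref{xi} give $-C/L\le E_L-Le_0\le0$ and
\begin{equation}\label{mass}
\sum_j\Re\sech\frac{\pi x_j}2+\int_\RR W\,|\log(1+Y_k)|\le\frac{CN}L.
\end{equation}
Put $\xi_j=e^{-\pi x_j/2}$ if $\Re x_j\ge0$, and $\xi_j=e^{\pi x_j/2}$ otherwise. Then $|\xi_j|\le1$ and
\[
\Re\sech\frac{\pi x_j}2\ge\frac{2\Re\xi_j}{|1+\xi_j^2|}\ge\Re\xi_j>0.
\]
Formula \eqref{fact} reads $t_k(x)=\pm F_+(w)F_-(1/w)$, where
\begin{equation}\label{Fpm}
F_\pm(w)=\prod_j\frac{1-\xi_jw}{1+\xi_jw}\;\exp\Big(\frac1\pi\int_0^1\frac{w\log(1+Y_k)}{1+\xi^2w^2}\,d\xi\Big).
\end{equation}
Here $F_+$ collects the zeros and the integral from the right half of the strip, and $F_-$ those from the left half.

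At $w=\pm i$ the exponent is imaginary, and is $O(N/L)$ by \eqref{mass}. The square of the product is a product of the unimodular numbers
\[
\frac{1-|\xi_j|^2\mp2i\Re\xi_j}{1-|\xi_j|^2\pm2i\Re\xi_j}.
\]
Each differs from $1$ by $4\Re\xi_j/|1+\xi_j^2|$. Thus $|t_k(i)^2-1|\le CN/L$, which proves the first two claims.

Let $N\le K$. We claim that all $|\xi_j|\le C_K/L$. If $|\Im x_j|\le1/2$, this follows from \eqref{mass}, because $|\xi_j|\le\sqrt2\Re\xi_j$. Otherwise one of the points $x=x_j\mp i$ has $|\Im x|\le1/2$, and \eqref{Tsys} gives $Y_k(x)=-1$. Since $|\omega_k(x)|\le e^{-L|\xi_j|/C}$, the claim follows again.

For odd $p$ we have $|\Re\xi_j^p|\le p|\xi_j|^{p-1}\Re\xi_j$. Also
\[
\int_0^1\frac{\xi^2}{(1-\xi)^2}\,|\log(1+Y_k)|\,d\xi\le\frac{C_K}{L^3}.
\]
To see this, use \eqref{mass} for $\xi\le C/L$, and $|\log(1+Y_k)|\le C\omega_k$ for $\xi\ge C/L$. Expanding \eqref{Fpm}, we find bounded real numbers $p_\pm$ such that
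\[
\log F_\pm(w)=-2\pi p_\pm w/L+O_K(|w|^3L^{-3}).
\]
This holds for $0<w\le L/C_K$. It also holds at $w=\pm i$, together with its first derivative. By \eqref{reg}, the overall sign is $\eta$ and $p_\pm=H_\pm+O_K(L^{-2})$.
\end{proof}

\section{Scaling limit}\label{s4}

\subsection{Ground state energy and correlation functions}

\begin{thm}\label{th1}
As $L\to\infty$ through even integers,
\[
E_L=Le_0-\frac{\pi v\,\cc}{6L}+o\Big(\frac1L\Big),\qquad v=\frac\pi2,\qquad\cc=\frac{3k}{k+2}.
\]
\end{thm}

Note that $\Delta=L(H-E_L)/(2\pi v)$. The next theorem shows in particular that $v$ is the velocity of the spin excitations.

Let $\cV$ be the vacuum Hilbert space of the WZW model of level $k$. It is generated from a unit vector $\Omega$ by two commuting families $J^a_n$, $\bar J^a_n$, each satisfying
\begin{equation}\label{KM}
[J_n^a,J_l^b]=i\epsilon_{abc}J^c_{n+l}+\frac k2\,n\,\delta^{ab}\delta_{n+l,0},\qquad(J_n^a)^*=J^a_{-n},
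\end{equation}
with $J^a_n\Omega=\bar J^a_n\Omega=0$ for $n\ge0$. Its Hamiltonian $D$ is defined by $D\Omega=0$, $[D,J_n^a]=-nJ_n^a$ and $[D,\bar J_n^a]=-n\bar J_n^a$. For a smooth function $f:\RR/\mathbb Z\to\RR^3$ with $f(x)=\sum_nf_ne^{-2\pi inx}$, put
\[
S_L(f)=\sum_{j=1}^Lf(j/L)\cdot S_j,\qquad\cJ(f)=\sum_{n,a}f_n^a\,(J_n^a+\bar J^a_{-n}).
\]
The operator $\cJ(f)$ is essentially self-adjoint on the vectors of finite energy \cite{GW}.

\begin{thm}\label{th2}
Let $f^{(1)},\dots,f^{(p)}$ be smooth functions as above, and let $L\to\infty$ through even integers.

{\rm(a)} If $\Re\tau_1,\dots,\Re\tau_{p-1}>0$, then
\begin{multline*}
\big\la\Omega_L,\,S_L(f^{(1)})\,e^{-\tau_1\Delta}\,S_L(f^{(2)})\cdots e^{-\tau_{p-1}\Delta}\,S_L(f^{(p)})\,\Omega_L\big\ra\\
\longrightarrow\big\la\Omega,\,\cJ(f^{(1)})\,e^{-\tau_1D}\,\cJ(f^{(2)})\cdots e^{-\tau_{p-1}D}\,\cJ(f^{(p)})\,\Omega\big\ra.
\end{multline*}
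For $p=2$ this also holds when $\Re\tau_1=0$.

{\rm(b)} If every $S_L(f)$ and $\cJ(f)$ is replaced by $e^{iS_L(f)}$ and $e^{i\cJ(f)}$, the convergence holds whenever all $\Re\tau_r\ge0$. This includes equal times and real times.
\end{thm}

Both theorems are proved in section~\ref{s5}.

\subsection{Consequences}

Introduce the Fourier modes of the spin density,
\[
X_n^a=\sum_{j=1}^Le^{-2\pi inj/L}S_j^a,\qquad[X_n^a,X_l^b]=i\epsilon_{abc}X^c_{n+l}.
\]
Part (a) gives, for real $t$,
\[
\la\Omega_L,X^a_{-n}e^{-it\Delta}X_n^b\Omega_L\ra\longrightarrow\frac{k|n|}2\,\delta^{ab}e^{-it|n|}.
\]
So at momentum $q=2\pi n/L$, with $n\neq0$ fixed, the static structure factor is asymptotic to $k|q|/4\pi$, and its weight concentrates at the frequency $v|q|$. By part (b), if $f$ points along a fixed axis, the law of $S_L(f)$ tends to a centred Gaussian law with variance $\frac k2\sum_n|n||f_n|^2$.

The constant $\cc$ of theorem~\ref{th1} is the Sugawara central charge of \eqref{KM}. The currents thus account for the whole leading finite-size correction. For the vector $\mathfrak{so}_3$ chain, $k=2$ and $\cc=3/2$, and the limiting currents are those of three free Majorana fermions.

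\section{Proofs}\label{s5}

In the first two subsections $t_m$ and $Y_m$ refer to the ground state. We write
\[
u_m=\log t_m,\qquad\ell_m=\log(1+Y_m),\qquad y_m=\frac{Y_m}{1+Y_m},\qquad\bar y_m=1-\frac1{(m+1)^2},
\]
with $\ell_0=0$. By \eqref{tbound},
\begin{equation}\label{ybound}
0\le\bar y_m-y_m\le Cm^{-3},\qquad y_k\le\ell_k\le C\omega_k.
\end{equation}

\subsection{The central charge}

Put $x=\theta+\frac2\pi\log2L$ and $\ve=e^{-\pi\theta/2}$. Then $\omega_k\to e^{-\ve}$ as $L\to\infty$. For each $m$, the functions $u_m=\kappa*\ell_m$ are bounded and equicontinuous. Any limit point, denoted by the same letters, satisfies \eqref{tbound} and
\begin{equation}\label{chiral}
u_m=\kappa*\ell_m,\qquad\log Y_m=u_{m-1}+u_{m+1}-\delta_{mk}\,\ve.
\end{equation}
By lemma~\ref{comp} this solution is unique. Comparing it with its translates shows that it is nondecreasing in $\theta$. The same lemma identifies its limits:
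\begin{equation}\label{plateau}
t_m(+\infty)=m+1,\qquad
t_m(-\infty)=\begin{cases}\sin\frac{\pi(m+1)}{k+2}\big/\sin\frac\pi{k+2},&m\le k,\\ m+1-k,&m\ge k.\end{cases}
\end{equation}
The half-line $x<0$ is treated in the same way. By \eqref{energy}, \eqref{xi}, \eqref{ybound} and dominated convergence,
\begin{equation}\label{limE}
L(E_L-Le_0)\longrightarrow-\frac12\int_0^\infty\ell_k\,d\ve.
\end{equation}

Let $\mathcal L$ be the Rogers dilogarithm, and write $[g]=g(+\infty)-g(-\infty)$. The definition of $\mathcal L$ and the symmetry of $\kappa$ give
\[
[\mathcal L(y_m)]=\tfrac12[\ell_m\log Y_m]-\int\ell_m'\log Y_m,\qquad
\int\big(u_{m+1}\ell_m'+u_m\ell'_{m+1}\big)=\tfrac12[\ell_m\ell_{m+1}].
\]
Sum the first identity over $m\le M$, where $M>k$, and use \eqref{chiral}. The terms $[\ell_m\ell_{m+1}]$ with $m<M$ cancel, leaving
\[
\sum_{m=1}^M[\mathcal L(y_m)]=\int_0^\infty\ell_k\,d\ve+\frac12[u_{M+1}\ell_M]-\int u_{M+1}\ell_M'.
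\]
By \eqref{plateau}, the last two terms are $O(M^{-1}\log M)$. On the left, $y_{m+k}(-\infty)=y_m(+\infty)$. Let $M\to\infty$ and use $\mathcal L(y)+\mathcal L(1-y)=\mathcal L(1)$. We obtain
\[
\int_0^\infty\ell_k\,d\ve=\sum_{j=1}^k\mathcal L\bigg(\frac{\sin^2\frac\pi{k+2}}{\sin^2\frac{\pi j}{k+2}}\bigg)=\frac{\pi^2}6\cdot\frac{3k}{k+2}.
\]
The last equality is the Kirillov--Reshetikhin identity \cite{KR,Ki}. With \eqref{limE}, this proves theorem~\ref{th1}.

\subsection{Response to a twist}

For fixed $L$, the simple eigenvalue $E_L$ continues to an analytic eigenvalue $E_L(\psi)$ of $H(\psi)$ near $\psi=0$. Put $k_L=-4LE_L''(0)$.

\begin{prop}\label{twist}
We have $k_L\to k$. For real $|\psi|\le1$, every eigenvalue $E$ of $H(\psi)$ satisfies
\begin{equation}\label{hyp}
L(\Re E-E_L)\ge-k_L\psi^2/8-C|\psi|^{5/2}.
\end{equation}
\end{prop}

\begin{proof}
We use a discrete maximum principle. Let $d_m\ge0$, $d_0=0$ and $\sigma\ge0$. Suppose that $2d_m\le\bar y_m(d_{m-1}+d_{m+1})+2\sigma/(m+1)$ for $0<m<M$. Then
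\begin{equation}\label{maxp}
d_m\le\sigma(m+1)+d_M\frac{m(m+2)}{M(M+2)},\qquad m\le M.
\end{equation}
Indeed, the right-hand side satisfies the recursion with equality, and $\bar y_m<1$.

\emph{Linearized equations.} The eigenvector $\Omega_L+\psi\Omega'+\dots$, with $\Omega'\perp\Omega_L$, is a joint eigenvector of the twisted transfer matrices. Let $\chi_m=\partial_\psi^2\log t_m|_{\psi=0}$ and $\bar\chi_m=m(m+2)/12$. Because $\Omega_L$ is a singlet, $\partial_\psi\cT_m$ has expectation $0$ and $\partial^2_\psi\cT_m$ has expectation $\bar\chi_mt_m$. For real $x$, the operator $\partial_\psi\cT_m$ is anti-Hermitian. Second-order perturbation theory gives
\[
\bar\chi_m-\chi_m=2\big\la\Omega',(1-\cT_m/t_m)\Omega'\big\ra.
\]
By proposition~\ref{ground} this is nonnegative, and for fixed $L$ it is bounded in $m$ and $x$. Differentiating \eqref{Tsys} and \eqref{reg}, we find
\begin{equation}\label{lin}
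\chi_m=\kappa*\alpha_m,\qquad\alpha_m=y_m(\chi_{m-1}+\chi_{m+1}),\qquad k_L=4L\int_\RR W\alpha_k,
\end{equation}
where $\alpha_0=0$. The constants $\bar\chi_m$ solve the first two equations with $\bar y_m$ in place of $y_m$. By \eqref{ybound}, estimate \eqref{maxp} applies to $d_m=\sup(\bar\chi_m-\chi_m)$ with $\sigma=C$. Letting $M\to\infty$ we get, uniformly in $L$,
\begin{equation}\label{chib}
0\le\bar\chi_m-\chi_m\le Cm,\qquad\tilde\alpha_m:=2\bar\chi_m-\alpha_m=O(m).
\end{equation}

\emph{The limit of $k_L$.} Pass to the limit in the variable $\theta$, along a subsequence. As for \eqref{limE}, it suffices to show that every limit point has $\int_0^\infty\alpha_k\,d\ve=k/2$. Put $\beta_m=\ell_m'\ge0$ and $(f,g)=\int f\,(\kappa*g)$. By \eqref{chiral} and \eqref{lin},
\[
\alpha_m\big(\kappa*\beta_{m-1}+\kappa*\beta_{m+1}-\delta_{mk}\ve'\big)=\beta_m\big(\kappa*\alpha_{m-1}+\kappa*\alpha_{m+1}\big).
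\]
Integrate and sum over $m\le M$, where $M\ge k$. The result is
\begin{equation}\label{wron}
\int_0^\infty\alpha_k\,d\ve=(\beta_M,\alpha_{M+1})-(\beta_{M+1},\alpha_M)
=2\bar\chi_{M+1}[u_M]-2\bar\chi_M[u_{M+1}]-r_M,
\end{equation}
with $r_M=(\beta_M,\tilde\alpha_{M+1})-(\beta_{M+1},\tilde\alpha_M)$. Since $[u_M]=\log\frac{M+1}{M+1-k}$, the first two terms together tend to $k/2$. So $r_M$ converges, and we must show that its limit is zero. Write
\begin{equation}\label{rM}
r_M=(\beta_{M+1},\tilde\alpha_{M+1})-(\beta_M,\tilde\alpha_M)-\int(u'_{M+1}-u_M')(\tilde\alpha_{M+1}+\tilde\alpha_M).
\end{equation}
The sequence $(\beta_M,\tilde\alpha_M)$ is bounded, because $\|u'_M\|_1=[u_M]=O(1/M)$.

For $m>k$ we have $u_m'=\kappa*(u'_{m-1}+u'_{m+1}+\nu_m)$, with $\|\nu_m\|_1=O(m^{-3})$. The Fourier transform of $\kappa$ is $1/(2\cosh p)$. Let $\phi_n$ be the Poisson kernel with Fourier transform $e^{-n|p|}$. The equation factorizes as
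\[
u_m'-\phi_1*u'_{m-1}=\phi_1*\big(u'_{m+1}-\phi_1*u_m'+\nu_m\big).
\]
Iterating towards $m=\infty$ gives $\|u'_{m+1}-\phi_1*u'_m\|_1=O(m^{-2})$. Hence, for each fixed $n$,
\[
\|u'_{m+n+1}-u'_{m+n}\|_1\le Cm^{-1}\|\phi_{n+1}-\phi_n\|_1+O_n(m^{-2}).
\]
As $n$ is arbitrary, $\|u'_{M+1}-u'_M\|_1=o(1/M)$. By \eqref{chib} and \eqref{rM}, the Ces\`aro means of $r_M$ tend to zero. Thus $k_L\to k$.

\emph{Real twist.} Let $\tilde t_m$ be a joint eigenvalue belonging to $E$, and put
\[
\delta_m=(\log|\tilde t_m|-u_m)^+,\qquad q_m=\log\frac{\sinh((m+1)\psi/2)}{(m+1)\sinh(\psi/2)}.
\]
The product formula for $\sinh$ gives $0\le q_m\le\psi^2\bar\chi_m/2$. We have
\[
e^{2q_m}=1-\bar y_m+\bar y_me^{q_{m-1}+q_{m+1}},
\]
and $y_m\le\bar y_m$, so $u_m+q_m$ is a supersolution. By \eqref{contr}, $|\tilde t_m|\le(m+1)e^{q_m}$. Lemma~\ref{comp} then gives $\delta_m\le q_m$.

For $z\ge0$ and $0\le y\le1$ one has $\log(1-y+ye^z)\le yz+(1-y)z^2/2$. So \eqref{sub} implies
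\[
\delta_m\le\kappa*\big(y_m(\delta_{m-1}+\delta_{m+1})\big)+C\psi^4m^2.
\]
Apply \eqref{maxp} to $d_m=\sup(\delta_m-\psi^2\chi_m/2)^+$. We may take $\sigma=C\psi^4M^3$, and $d_M\le C\psi^2M$ by \eqref{chib}. Choosing $M>k+1$ of order $|\psi|^{-1/2}$ gives $d_{k\pm1}\le C|\psi|^{5/2}$. Therefore
\[
\log(1+\omega_k|\tilde t_{k-1}\tilde t_{k+1}|)\le\ell_k+y_k(e^{\delta_{k-1}+\delta_{k+1}}-1)\le\ell_k+\tfrac12\psi^2\alpha_k+C|\psi|^{5/2}\omega_k.
\]
Now \eqref{hyp} follows from \eqref{enineq}, \eqref{xi} and \eqref{lin}.
\end{proof}

\subsection{Energy bounds}

Define the modes of the lattice spin current, and a uniformly bounded tensor, by
\[
I_n^a=\frac{2i}\pi\sum_je^{-2\pi in(j+1/2)/L}[h_j,Z_j^a],\qquad G^{ab}=-\frac4L\sum_j[Z_j^a,[Z_j^b,h_j]].
\]
Put $n_L=\frac L\pi\sin\frac{\pi n}L$. Since $h_j$ commutes with $S_j+S_{j+1}$, direct calculation gives
\begin{equation}\label{cont}
[\Delta,X_n^a]=-n_LI_n^a,\qquad[X_n^a,I_{-n}^b]=i\cos\frac{\pi n}L\,\epsilon_{abc}I_0^c+n_LG^{ab}.
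\end{equation}
Let $\Delta(\vartheta)=\frac L{\pi^2}(H[A]-E_L)$, with all $A_j=2\pi\vartheta/L$. For bounded complex $\vartheta$,
\begin{equation}\label{Dth}
\Delta(\vartheta)=\Delta-\vartheta I_0^3+\tfrac12\vartheta^2G^{33}+O(1/L).
\end{equation}

\begin{lemma}\label{bounds}
For all $n$ and $L$,
\[
\|N^{-1/2}I_n^aN^{-1/2}\|\le C,\qquad\|N^{1/2}X_n^a\Pi_K\|\le C(1+n^2)K^4.
\]
\end{lemma}

\begin{proof}
By rotation invariance we may take $a=3$. For the first bound, expand $H[A]\ge E_L$ to second order in $A$, with $LA_j$ equal to plus or minus the real or imaginary part of $e^{2\pi in(j+1/2)/L}$.

The second bound is trivial if $L\le4\max(1,|n|)$, since $\|X_n^a\|\le sL$ and $\|N\|\le CL^2$. Let $0<|n|<L/4$. Let $X=\sum_jg_jS_j^3$, where $g_j$ is $\cos(2\pi nj/L)$ or $\sin(2\pi nj/L)$. The equation $f_{j-2}-f_j=g_j/L$ has a periodic solution of the same frequency, with $|f_{j+1}-f_j|\le1/L$. For $Q_\lambda=\exp(i\lambda\sum_jf_jS_j^3)$ we have
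\begin{equation}\label{loop}
e^{i\lambda X/L}-1=Q_\lambda^{-1}(U^2-1)Q_\lambda U^{-2}+(U^{-2}-1).
\end{equation}
As in \cite{LSM}, the terms linear in $\lambda$ cancel in the sum
\[
Q_\lambda^{-1}NQ_\lambda+Q_\lambda NQ_\lambda^{-1}\le2N+C\lambda^2.
\]
Hence $\|N^{1/2}Q_\lambda N^{-1/2}\|^2\le C(1+\lambda^2)$. By \eqref{loop} and proposition~\ref{low},
\[
\|N^{-1/2}(e^{i\lambda X/L}-1)N^{-1/2}\|\le C(1+\lambda^2)/L.
\]
There is a Schwartz function $\phi$ with $x=\int(e^{i\lambda x}-1)\phi(\lambda)\,d\lambda$ for $|x|\le s$. Integrating against it gives $\|N^{-1/2}XN^{-1/2}\|\le C$.

Next, $2XNX=[X,[\Delta,X]]+X^2N+NX^2$, and the double commutator has norm at most $Cn^2$. So $B=\|N^{1/2}X\Pi_K\|^2$ satisfies
\[
B\le Cn^2+K\|X\Pi_K\|^2\le Cn^2+K\|\Pi_{2K}X\Pi_K\|^2+B/2.
\]
Thus $B\le C(n^2+K^3)$. Finally, $X_0^3=-i[X^1_1,X^2_{-1}]$ commutes with $N$. Hence $\|X_0^3\Pi_K\|=\|\Pi_KX_0^3\Pi_K\|\le CK^3$.
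\end{proof}

\subsection{Left and right currents}

Fix a free ultrafilter on the even integers. From now on, limits in $L$ are taken along it. The limits in theorem~\ref{th2} will not depend on this choice, so they will be ordinary limits.

Bounded sequences $(v_L)$ with $v_L\in V_k^{\otimes L}$, taken modulo null sequences, form a Hilbert space $\widetilde\cH$ with scalar product $\lim\la v_L,v'_L\ra$. Uniformly bounded sequences of operators act on it. Let $\cH_K$ be the range of $\Pi_K$ in $\widetilde\cH$, and let $\cH=\bigcup_K\cH_K$. The operators $\Delta$, $P$ and $H_\pm$ act on $\cH$, commute, and are bounded on each $\cH_K$. By lemma~\ref{bounds}, $X_n^a$ maps $\cH$ into its closure.

\begin{prop}\label{split}
There are two commuting families $J_n^a$, $\bar J_n^a$ on $\cH$ such that
\[
X_n^a=J_n^a+\bar J^a_{-n},\qquad[\Delta,J_n^a]=-nJ_n^a,\qquad[\Delta,\bar J_n^a]=-n\bar J_n^a.
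\]
Both satisfy \eqref{KM}, with $k$ replaced by one symmetric operator $\hat k$. This operator commutes with both families and with $\Delta$.
\end{prop}

\begin{proof}
Let $O_j(x)=U^j\tr_0\big(S_0^aT_k(x)\big)U^{-j}$. Rotation invariance of the $R$-matrix gives $[S_j^a,\cT_k(x)]=O_{j-1}(x)-O_j(x)$. By summation by parts, $[X_n^a,\cT_k(x)]$ is a combination of the $O_j(x)$ whose coefficients have absolute sum at most $2\pi|n|$. Since $U$ commutes with $\cT_k(x')$, estimate \eqref{comm} yields
\begin{equation}\label{key}
\big\|\big[[X_n^a,\cT_k(x)],\cT_k(x')\big]\big\|\le\frac{C|n|}{|x-x'|}.
\end{equation}

Fix $K$ and $n\ne0$, and put $X=\Pi_KX_n^a\Pi_K$. For large $L$, the relation $UX_n^aU^{-1}=e^{2\pi in/L}X_n^a$ gives $[\eta,X]=0$ and $[P,X]=-nX$. Take $x'=-x$ and $e^{\pi x/2}=rL/2\pi$, with small fixed $r>0$. The right-hand side of \eqref{key} tends to zero. By \eqref{expan}, $\eta\cT_k(\pm x)=1-rH_\pm+O_K(r^2)$ on $\cH_K$. Dividing by $r^2$ and letting $r\to0$, we find $[[X,H_+],H_-]=0$. Equivalently,
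\begin{equation}\label{wave}
[\Delta,[\Delta,X]]=n^2X.
\end{equation}
So $X$ is a sum of two operators which shift $\Delta$ by $\pm n$. As $K$ is arbitrary, $X_n^a$ maps $\cH_K$ into $\cH_{K+|n|+1}$. Thus the $X_n^a$ preserve $\cH$. There they satisfy \eqref{wave} and their lattice commutation relations. For $n\ne0$ define
\[
J_n^a=\tfrac12\big(X_n^a-n^{-1}[\Delta,X_n^a]\big),\qquad\bar J_{-n}^a=\tfrac12\big(X_n^a+n^{-1}[\Delta,X_n^a]\big).
\]
They have the required adjoints. Their weights under $(\ad H_+,\ad H_-)$ are $(-n,0)$ and $(0,n)$.

Separate the weights in $[X_n^a,X_l^b]=i\epsilon_{abc}X_{n+l}^c$, where $n,l\ne0$. For $n+l\ne0$ we get $[J_n^a,J_l^b]=i\epsilon_{abc}J_{n+l}^c$, and the same for $\bar J$. For $n\ne l$ we get $[J_n^a,\bar J^b_{-l}]=0$. This extends to $n=l$, because $J_n^a$ is a commutator of modes $J_{2n}$ and $J_{-n}$.

Let $\mathfrak a$ be the Lie algebra generated by the $J_n^a$, $n\ne0$. By the Jacobi identity, $\ad[J_n^a,J_{-n}^b]$ agrees with $i\epsilon_{abc}\ad X_0^c$ on all modes $J_l$ with $l\ne0,\pm n$. These modes generate $\mathfrak a$, so the two derivations agree on $\mathfrak a$. The $J_n^a$ therefore define a homomorphism from the loop algebra of $\mathfrak{sl}_2$ to $\mathfrak a$ modulo its centre.

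The affine algebra is the universal central extension of the loop algebra \cite{G}, so this homomorphism lifts to a homomorphism from the affine algebra to $\mathfrak a$. The lift reproduces the $J_n^a$ with $n\ne0$, since they are commutators of nonzero modes. It defines $J_0^a$ and the level. These are symmetric and commute with $\Delta$, as their expressions through $[J_1^a,J_{-1}^b]$ show. The same applies to $\bar J$. Finally, $[X_1^a,X_{-1}^b]=i\epsilon_{abc}X_0^c$ shows that $X_0^a=J_0^a+\bar J_0^a$ and that the two levels agree.
\end{proof}

\subsection{The level}

By lemma~\ref{bounds}, the $I_n^a$ define sesquilinear forms on $\cH$. For $n\ne0$, relation \eqref{cont} gives $I_n^a=J_n^a-\bar J_{-n}^a$. The twist couples to the mode $n=0$, which we reach by locality.

Let $\mu$ be a smooth even probability density supported in $[-\tau,\tau]$, with $\tau$ small. Put $\hat\mu=\int\mu(t)\cos t\,dt$. For an operator $O$ write
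\[
O(t)=e^{it\Delta}Oe^{-it\Delta},\qquad O^\mu=\int\mu(t)\,O(t)\,dt,\qquad\widehat O=\int\mu(t)\int_0^tO(t')\,dt'\,dt.
\]
Then $i[\Delta,\widehat O]=O^\mu-O$. Together with lemma~\ref{bounds}, this gives
\begin{equation}\label{Ihat}
\|N^{1/2}\widehat I_n^a\,\Pi_K\|\le C_K
\end{equation}
uniformly in $n$, $L$ and $\tau$. Similarly, $[\Delta,O^\mu]=i\int\mu'(t)O(t)\,dt$. So for fixed $n$, $K$ and $\mu$,
\begin{equation}\label{smooth}
\sup_L\|N(X_n^a)^\mu\,\Pi_K\|<\infty,\qquad\sup_L\|N^{1/2}(I_0^a)^\mu\,\Pi_K\|<\infty.
\end{equation}
By \eqref{cont}, $(X_n^a)^\mu=X_n^a-in_L\widehat I_n^a$, and hence
\begin{equation}\label{Bn}
[(X_n^a)^\mu,I^b_{-n}]=i\cos\frac{\pi n}L\,\epsilon_{abc}I_0^c+n_LB_n^{ab},\qquad B_n^{ab}=G^{ab}-i[\widehat I_n^a,I_{-n}^b].
\end{equation}

\begin{lemma}\label{local}
As forms on $\cH_K$, we have $I_0^a=J_0^a-\bar J_0^a$ and $B_0^{33}=\hat k+O_K(\tau)$.
\end{lemma}

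\begin{proof}
Write $B_n-G=\sum_{-L/2<j\le L/2}e^{-2\pi inj/L}b_j$, where $b_j$ collects the commutators of bond currents displaced by $j$. The evolution involved lasts at most $\tau L/\pi^2$ in the time of $H$. The Lieb--Robinson bound \cite{LR} gives $\|b_j\|\le CL\,e^{C\tau L-|j|}$.

Choose a smooth cutoff $\phi$ on $\RR/\mathbb Z$, equal to $1$ for $|x|\le2C\tau$, by rescaling a fixed bump function. Then
\[
(e^{\mp2\pi ix}-1)\phi(x)=\sum_pc_pe^{-2\pi ipx},\qquad\sum_p|c_p|=O(\tau).
\]
It follows that $B_{\pm1}-B_0=\sum_pc_p(B_p-G)+o(1)$ as $L\to\infty$. By \eqref{Ihat} and lemma~\ref{bounds}, $\|\Pi_KB_p\Pi_K\|\le C_K$ for all $p$. Hence $B_{\pm1}=B_0+O_K(\tau)$ on $\cH_K$.

By \eqref{smooth} and lemma~\ref{bounds}, intermediate states with $N>K'$ contribute $O(K'^{-1/2})$ to the left-hand side of \eqref{Bn}, taken between vectors of $\cH_K$. Its limit can therefore be computed from proposition~\ref{split}. For $n=\pm1$ we obtain
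\[
\hat\mu\,\big(i\epsilon_{abc}(J_0^c-\bar J_0^c)\pm\hat k\,\delta^{ab}\big)=i\epsilon_{abc}I_0^c\pm B^{ab}_{\pm1}.
\]
Adding the two equations and letting $\tau\to0$ proves the first claim. Taking $a=b=3$ proves the second.
\end{proof}

Let $\cN$ be the kernel of $\Delta$ in $\cH$. It contains $\Omega=(\Omega_L)$, and it is preserved by $J_0^a$, $\bar J_0^a$ and $\hat k$.

\begin{prop}\label{level}
We have $J_n^a\Omega=\bar J_n^a\Omega=0$ for $n\ge0$, and $\hat k\Omega=k\Omega$.
\end{prop}

\begin{proof}
The positive modes annihilate $\cN$, since $\Delta\ge0$. By proposition~\ref{ground}, $\Delta(\vartheta)\ge0$ for real $\vartheta$. So \eqref{Dth} gives $\la v,I_0^3v\ra=0$ for $v\in\cN$, and likewise for the other components. By lemma~\ref{local}, $J_0^a=\bar J_0^a$ on $\cN$. These two actions of $\mathfrak{sl}_2$ commute, so both vanish. In particular $X_0^a=0$ on $\cN$.

It follows that, for some $\delta>0$ and all $L$ in a set of the ultrafilter,
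\begin{equation}\label{gap}
\Delta\ge\delta\quad\text{on the orthogonal complement of the singlets}.
\end{equation}
Otherwise, eigenvectors of nonzero spin would define a unit vector $v\in\cN$ with $\sum_a\|X_0^av\|^2\ge2$. It also follows that every $v\in\cN$ is represented by singlets $v_L$ in the range of $\Pi_2$, with $\|\Delta v_L\|\to0$.

Write $I=I_0^3$. By lemma~\ref{local}, $\Pi_KI^\mu v_L\to0$ for every $K$. So $I^\mu v_L\to0$ by \eqref{smooth}. Thus, in the identity
\[
i\Delta\widehat Iv_L=i\widehat I\Delta v_L+I^\mu v_L-Iv_L,
\]
the first two terms on the right tend to zero after multiplication by $N^{-1/2}$. All the vectors here have spin one. By \eqref{gap}, $N^{1/2}(\widehat Iv_L-i\Delta^{-1}Iv_L)\to0$. Insert this into $B_0^{33}$ and let $\tau\to0$ in lemma~\ref{local}. We obtain
\begin{equation}\label{stiff}
\la v,\hat kv\ra=\lim\big\la v_L,(G^{33}-2I\Delta^{-1}I)v_L\big\ra.
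\end{equation}
For $v_L=\Omega_L$, the expression under the limit is the second derivative of the lowest eigenvalue of $\Delta(\vartheta)$ at $\vartheta=0$. Since $\psi=\pm2\pi i\vartheta$, it equals $k_L$. Hence $\la\Omega,\hat k\Omega\ra=k$.

It remains to prove that $\hat k\le k$ on $\cN$. Suppose that a unit vector $v\in\cN$ has $\la v,\hat kv\ra>k'>k$. Decompose $V_k^{\otimes L}$ into the even and odd subspaces of the rotation by $\pi$ about the first axis. For real $\sigma$, this rotation takes $\Delta(i\sigma)$ to its adjoint. Therefore
\[
\Delta(i\sigma)=\begin{pmatrix}M_+&-M_0^*\\M_0&M_-\end{pmatrix},
\]
where $M_\pm$ are Hermitian. By \eqref{Dth}, $M_\pm$ are restrictions of $\Delta-\sigma^2G^{33}/2+O(1/L)$, and $M_0=-i\sigma I+O(1/L)$. Singlets are even, so \eqref{gap} gives $M_-\ge\delta/2$ for small $\sigma$ and large $L$. For $\lambda\le0$ consider the Hermitian Schur complement
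\[
M(\lambda)=M_+-\lambda+M_0^*(M_--\lambda)^{-1}M_0.
\]
It is positive definite as $\lambda\to-\infty$. At $\lambda'=-k'\sigma^2/2$, we have
\[
(M_--\lambda')^{-1}\le\big(1+O(\sigma^2)+o(1)\big)\Delta^{-1}
\]
on the odd subspace. So \eqref{stiff} gives
\[
\lim\la v_L,M(\lambda')v_L\ra\le\tfrac12\sigma^2\big(k'-\la v,\hat kv\ra\big)+O(\sigma^4).
\]
This is negative for small $\sigma\neq0$. Hence $M(\lambda)$ is singular for some $\lambda<\lambda'$, and this $\lambda$ is an eigenvalue of $\Delta(i\sigma)$. But \eqref{hyp}, with $\psi=2\pi\sigma$, gives $\lambda\ge-k_L\sigma^2/2-C|\sigma|^{5/2}$. Since $k_L\to k<k'$, this is a contradiction for small $\sigma$.

Thus $k-\hat k$ is nonnegative on $\cN$ and has expectation zero in $\Omega$. It therefore annihilates $\Omega$.
\end{proof}

\subsection{Correlation functions}

By propositions~\ref{split} and \ref{level}, the closed subspace of $\widetilde\cH$ generated from $\Omega$ by the currents is $\cV$. On its vectors of finite energy, $\Delta$ acts as $D$. The Fourier coefficients of a smooth $f$ decrease rapidly. So, by lemma~\ref{bounds}, $S_L(f)$ acts on these vectors as $\cJ(f)$, provided that they are represented by sequences of bounded energy. This already proves part (a) of theorem~\ref{th2} for $p=2$ and $\Re\tau_1\ge0$.

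Lemma~\ref{bounds} also shows that $S_L(f)e^{-\tau\Delta}$ is bounded uniformly in $L$ when $\Re\tau>0$. It defines a bounded operator on $\widetilde\cH$. By density, this operator agrees with $\cJ(f)e^{-\tau D}$ on all of $\cV$. Multiplying such operators proves part (a).

The resolvents $(S_L(f)\pm i)^{-1}$ also act on $\widetilde\cH$. They send $(\cJ(f)\pm i)v$ to $v$ for every $v\in\cV$ of finite energy. By essential self-adjointness, they agree with $(\cJ(f)\pm i)^{-1}$ on $\cV$. By the Stone--Weierstrass theorem, $\phi(S_L(f))$ acts on $\cV$ as $\phi(\cJ(f))$ for every $\phi\in C_0(\RR)$. Apply this to $\phi(x)$ and to $e^{ix}\phi(x)$. The vectors $\phi(\cJ(f))v$ are dense in $\cV$, so $e^{iS_L(f)}$ acts there as $e^{i\cJ(f)}$. For $\Re\tau\ge0$, the contractions $e^{-\tau\Delta}$ act on $\cV$ as $e^{-\tau D}$. This proves part (b).

\section*{Conclusion}

For every spin $s$, we have shown that the spin density of the $\mathfrak{so}_3$-invariant integrable antiferromagnet converges to the WZW currents of level $2s$, and that the ground state energy has the corresponding central charge. The chiral splitting comes directly from the $RTT$ relation. The level and the central charge come from the fusion relations.

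Affleck's prediction contains further statements which are not proved here. Proposition~\ref{split} gives two current algebras on all states of energy $O(1/L)$, but we have identified only the module generated by the ground state. We have not determined the other primary states or their multiplicities. We have also not treated the staggered part of the spin correlations.

The estimate \eqref{key} uses only unitarity, crossing symmetry and the behaviour of the $R$-matrix at infinity. We expect the method to apply to the $\mathfrak{so}_N$ chains of higher rank. This would require analogues of section~\ref{s3} and of proposition~\ref{twist} for their fusion relations.

\begin{thebibliography}{99}

\bibitem{FST} L.~D.~Faddeev, E.~K.~Sklyanin, L.~A.~Takhtajan, \textsl{Quantum inverse problem method. I}, Theor. Math. Phys. {\bf 40} (1979) 688.

\bibitem{ZZ} A.~B.~Zamolodchikov, Al.~B.~Zamolodchikov, \textsl{Factorized $S$-matrices in two dimensions as the exact solutions of certain relativistic quantum field theory models}, Ann. Phys. {\bf 120} (1979) 253.

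\bibitem{LPRS} A.~Liashyk, S.~Z.~Pakuliak, E.~Ragoucy, N.~A.~Slavnov, \textsl{Bethe vectors for orthogonal integrable models}, \texttt{arXiv:1906.03202}.

\bibitem{LP} A.~Liashyk, S.~Z.~Pakuliak, \textsl{Algebraic Bethe ansatz for $\mathfrak{o}_{2n+1}$-invariant integrable models}, \texttt{arXiv:2008.03664}.

\bibitem{LPR25} A.~Liashyk, S.~Pakuliak, E.~Ragoucy, \textsl{Scalar products and norm of Bethe vectors in $\mathfrak{o}_{2n+1}$ invariant integrable models}, SciPost Phys. {\bf 19} (2025) 023.

\bibitem{LPR26} A.~Liashyk, S.~Pakuliak, E.~Ragoucy, \textsl{Bethe vectors in quantum integrable models with classical symmetries}, \texttt{arXiv:2601.00713}.

\bibitem{T} L.~A.~Takhtajan, \textsl{The picture of low-lying excitations in the isotropic Heisenberg chain of arbitrary spins}, Phys. Lett. A {\bf 87} (1982) 479.

\bibitem{B} H.~M.~Babujian, \textsl{Exact solution of the isotropic Heisenberg chain with arbitrary spins: thermodynamics of the model}, Nucl. Phys. B {\bf 215} (1983) 317.

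\bibitem{A1} I.~Affleck, \textsl{Exact critical exponents for quantum spin chains, non-linear $\sigma$-models at $\theta=\pi$ and the quantum Hall effect}, Nucl. Phys. B {\bf 265} (1986) 409.

\bibitem{A2} I.~Affleck, \textsl{Universal term in the free energy at a critical point and the conformal anomaly}, Phys. Rev. Lett. {\bf 56} (1986) 746.

\bibitem{W} E.~Witten, \textsl{Non-abelian bosonization in two dimensions}, Comm. Math. Phys. {\bf 92} (1984) 455.

\bibitem{AH} I.~Affleck, F.~D.~M.~Haldane, \textsl{Critical theory of quantum spin chains}, Phys. Rev. B {\bf 36} (1987) 5291.

\bibitem{KBP} A.~Kl\"umper, M.~T.~Batchelor, P.~A.~Pearce, \textsl{Central charges of the 6- and 19-vertex models with twisted boundary conditions}, J. Phys. A {\bf 24} (1991) 3111.

\bibitem{S} J.~Suzuki, \textsl{Spinons in magnetic chains of arbitrary spins at finite temperatures}, J. Phys. A {\bf 32} (1999) 2341.

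\bibitem{YY} C.~N.~Yang, C.~P.~Yang, \textsl{One-dimensional chain of anisotropic spin-spin interactions. I, II}, Phys. Rev. {\bf 150} (1966) 321, 327.

\bibitem{K} K.~K.~Kozlowski, \textsl{On condensation properties of Bethe roots associated with the XXZ chain}, Comm. Math. Phys. {\bf 357} (2018) 1009.

\bibitem{DKKMT} H.~Duminil-Copin, K.~K.~Kozlowski, D.~Krachun, I.~Manolescu, T.~Tikhonovskaia, \textsl{On the six-vertex model's free energy}, Comm. Math. Phys. {\bf 395} (2022) 1383.

\bibitem{DKLM} H.~Duminil-Copin, K.~K.~Kozlowski, P.~Lammers, I.~Manolescu, \textsl{Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$}, preprint (2026).

\bibitem{OS} T.~J.~Osborne, A.~Stottmeister, \textsl{Conformal field theory from lattice fermions}, Comm. Math. Phys. {\bf 398} (2023) 219.

\bibitem{KRS} P.~P.~Kulish, N.~Yu.~Reshetikhin, E.~K.~Sklyanin, \textsl{Yang--Baxter equation and representation theory: I}, Lett. Math. Phys. {\bf 5} (1981) 393.

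\bibitem{KR} A.~N.~Kirillov, N.~Yu.~Reshetikhin, \textsl{Exact solution of the integrable XXZ Heisenberg model with arbitrary spin. I, II}, J. Phys. A {\bf 20} (1987) 1565, 1587.

\bibitem{KP} A.~Kl\"umper, P.~A.~Pearce, \textsl{Conformal weights of RSOS lattice models and their fusion hierarchies}, Physica A {\bf 183} (1992) 304.

\bibitem{BLZ} V.~V.~Bazhanov, S.~L.~Lukyanov, A.~B.~Zamolodchikov, \textsl{Integrable structure of conformal field theory, quantum KdV theory and thermodynamic Bethe ansatz}, Comm. Math. Phys. {\bf 177} (1996) 381.

\bibitem{LSM} E.~Lieb, T.~Schultz, D.~Mattis, \textsl{Two soluble models of an antiferromagnetic chain}, Ann. Phys. {\bf 16} (1961) 407.

\bibitem{SS} B.~S.~Shastry, B.~Sutherland, \textsl{Twisted boundary conditions and effective mass in Heisenberg--Ising and Hubbard rings}, Phys. Rev. Lett. {\bf 65} (1990) 243.

\bibitem{GW} R.~Goodman, N.~R.~Wallach, \textsl{Structure and unitary cocycle representations of loop groups and the group of diffeomorphisms of the circle}, J. Reine Angew. Math. {\bf 347} (1984) 69.

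\bibitem{Ki} A.~N.~Kirillov, \textsl{Dilogarithm identities}, Progr. Theor. Phys. Suppl. {\bf 118} (1995) 61.

\bibitem{G} H.~Garland, \textsl{The arithmetic theory of loop groups}, Publ. Math. IH\'ES {\bf 52} (1980) 5.

\bibitem{LR} E.~H.~Lieb, D.~W.~Robinson, \textsl{The finite group velocity of quantum spin systems}, Comm. Math. Phys. {\bf 28} (1972) 251.

\end{thebibliography}
\end{document}
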